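# Knot spaces are not homotopy invariants: an obstruction from parameterized fixed-point theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge 4$ we exhibit homotopy equivalent closed smooth $d$-manifolds whose spaces of embedded circles are not homotopy equivalent. Their components are distinguished by homology in degree $d-3$, the lowest degree in which this can happen. For $d=4$ they are distinguished by their fundamental groups. The discrepancy comes from the Geoghegan–Nicas trace of a homotopy equivalence. For certain homotopy types, a Betti number of the knot space changes exactly when the Dennis trace of the Whitehead torsion is nonzero.

## 1. Introduction

Throughout, $M$ is a closed connected smooth manifold of dimension $d\geq4$. Write $\mathcal LM$ for its space of smooth free loops and
$$\mathcal KM=\operatorname{Emb}(S^1,M)\subset \mathcal LM$$
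for its space of knots. This inclusion is $(d-3)$-connected. The components $\mathcal K_\alpha M\subset\mathcal L_\alpha M$ are therefore indexed by conjugacy classes $\alpha$ in $\pi_1M$, and their homology below degree $d-3$ depends only on the homotopy type of $M$.

Viro [Vi] asked whether $\mathcal KM$ can see the smooth structure of a $4$-manifold. The known results put upper bounds on what it sees. Arone–Szymik [AS] proved that its $(2d-7)$-type is a homeomorphism invariant, which for $d=4$ includes its fundamental groups. Knudsen–Kupers [KK] proved the same for its whole homotopy type when $M$ is a simply connected $4$-manifold. Cha [Cha] recently constructed Dax invariants of $4$-manifolds homologically, with no smoothing. These results leave a more basic problem open.

**Question.** Is the homotopy type of $\mathcal KM$ determined by the homotopy type of $M$?

We show that the answer is no in every dimension $d\ge4$. We know of no earlier counterexample in any of these dimensions.

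Our starting point is the work of Kenigsberg–Porcelli [KP] on the Goresky–Hingston coproduct [GH], which Naef [Na] had shown is not homotopy invariant. They thicken a homotopy equivalence $f:M\to N$ to a codimension $0$ embedding. The defect of the coproduct is then carried by the circles of fixed points of a deformation retraction. These circles define the Geoghegan–Nicas trace $[T]$ of $f$ [GN].

To apply this to knots, we use the exact sequence
$$H_{d-2}(\mathcal L_\alpha M;A)\xrightarrow{\ \delta\ }R_\alpha\otimes A\longrightarrow H_{d-3}(\mathcal K_\alpha M;A)\longrightarrow H_{d-3}(\mathcal L_\alpha M;A)\to0. \tag{1.1}$$
Here $A$ is any abelian group, $R_\alpha$ depends only on $\pi_1M$ and the orientation character, and $\delta$ counts double points. We first determine how $\delta$ transforms.

**Theorem 1.** *Let $f:M\to N$ be a homotopy equivalence of closed connected $d$-manifolds, and use it to identify the sources and the targets of $\delta_M$ and $\delta_N$. Then*
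$$2(\delta_N-\delta_M)=\pm\,\Xi\circ B,$$
*where $B$ rotates loops and $\Xi$ is the intersection pairing with $[T]$ defined in §4.1.*

**Corollary 1.1.** *If $f$ is simple, then $H_{d-3}(\mathcal K_\alpha M;\mathbb F)\cong H_{d-3}(\mathcal K_{f\alpha}N;\mathbb F)$ for every $\alpha$ and every field $\mathbb F$ of characteristic different from $2$.*

An equivalence of knot spaces need not be induced by a map of manifolds, so Theorem 1 does not yet answer the question. We must make the defect visible in the abstract homology groups.

Let $L(m;q_1,\dots,q_n)$ be the quotient of $S^{2n-1}\subset\mathbb C^n$ by $g=\operatorname{diag}(e^{2\pi i q_j/m})$, where the $q_j$ are prime to $m$. Write $b_i$ for Betti numbers.

**Theorem 2.** *Let $p\ge5$ be prime and $k\geq4$ even. Let $M=L(p;1,\dots,1)\times S^k$, with the lens space of dimension $2p-1$. For every homotopy equivalence $f:M\to N$ of closed manifolds,*
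$$b_{d-3}(\mathcal KN;\mathbb F_p)\le b_{d-3}(\mathcal KM;\mathbb F_p).$$
*Equality holds if and only if the Dennis trace of the Whitehead torsion of $f$ vanishes in $H_1(\mathcal LN,N)$.*

The same mechanism separates a classical pair of manifolds. For $k=4$ these are Milnor's $h$-cobordant manifolds [M1].

**Theorem 3.** *For every even $k\ge2$,*
$$b_k\big(\mathcal K(L(7;1,1)\times S^k);\mathbb F_7\big)=b_k\big(\mathcal K(L(7;1,2)\times S^k);\mathbb F_7\big)+2<\infty .$$

In even dimensions we replace the sphere by a twisted circle. For a lens space $Q$ with $m$ even, put
$$M(Q)=(S^{2n-1}\times \mathbb R/\mathbb Z)\big/\big((z,\theta)\sim(gz,-\theta)\big).$$

**Theorem 4.** *For $n\ge2$, the closed $2n$-manifolds*
$$M=M\big(L(8n;1,\dots,1)\big),\qquad N=M\big(L(8n;1,\dots,1,4n+1)\big)$$
*are homotopy equivalent. For every component of $\mathcal KM$, the group $H_{2n-3}(-;\mathbb Z)$ has an element of order $n$. For some component of $\mathcal KN$ it is torsion-free.*

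Theorems 3 and 4 give our main result.

**Theorem 5.** *For every $d\ge4$ there are homotopy equivalent closed smooth $d$-manifolds $M$ and $N$ with $\mathcal KM\not\simeq\mathcal KN$. No bijection between their components preserves the isomorphism type of $H_{d-3}(-;\mathbb Z)$. For $d=4$, none preserves the isomorphism type of $\pi_1$.*

Thus "homeomorphic" cannot be weakened to "homotopy equivalent" in the theorem of Arone–Szymik, in any dimension $d\ge4$.

**Remark 1.2.** Longoni–Salvatore [LS] showed that configuration spaces are not homotopy invariants, although their homology groups are [AK]. Naef–Safronov [NS] obtained a variant of the formula of [KP] independently. They deduced that an equivalence with nonzero trace does not extend to the presheaves of embedding calculus. That statement concerns a given map and an entire presheaf, and does not distinguish individual knot spaces.

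Sequence (1.1) is a homological form of the first case of Dax's theorem [Da]; see also [Ko]. The map $\delta$ is a version of the Chas–Sullivan cobracket [CS]. Hingston–Wahl [HW] showed that the coproduct vanishes on families of simple loops. Our computation in §5 extends those of [Na] and [NRW] in dimension three.

### 1.1. Generalisations

Our examples are orientable in odd dimensions and non-orientable in even dimensions. We do not know whether there are orientable examples in dimension four. Our method also says nothing about simply connected manifolds, for which $R_\alpha=0$.

### 1.2. Structure of the paper

Section 2 fixes conventions. Section 3 establishes (1.1) and relates $\delta$ to the coproduct. Section 4 proves Theorem 1. Section 5 computes the coproduct of a lens space from the fixed points of a homotopy. Section 6 proves Theorems 2 and 3, and Section 7 proves Theorems 4 and 5.

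## 2. Preliminaries

### 2.1. Figure eights

We take $S^1=\mathbb R/\mathbb Z$ and write $\operatorname{ev}_t(\gamma)=\gamma(t)$. Let $\pi=\pi_1M$, with orientation character $\omega$ and orientation system $\mathcal O$. The definitions in this section and §3.1 also apply when $d=3$.

A *figure eight* is an ordered pair of loops with a common base point, called its *lobes*. It is *essential* if neither lobe is null-homotopic. Let $S(M)$ be $H_0$ of the space of essential figure eights, with coefficients in $\mathcal O$ at the base point.

After orienting the universal cover, $S(M)$ has generators $[a,b]$ for $a,b\in\pi\setminus\{1\}$, with relations
$$[cac^{-1},cbc^{-1}]=\omega(c)[a,b].$$
A symbol with a trivial entry is read as zero. Let $R(M)$ be the quotient of $S(M)$ by
$$[b,a]=(-1)^{d-1}[a,b].$$
It splits as $\bigoplus_\alpha R_\alpha$ according to the conjugacy class of $ab$.

### 2.2. Counting solutions

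Our operations count solutions of an equation between two points of a manifold. The unknowns are a point of a cycle of loops and some real parameters. We use piecewise smooth singular cycles, perturbed so that the solutions being counted are transverse on every face. A solution carries the coefficient of its simplex, and the local orientation of the target induced by the derivative of the equation.

Each solution determines a figure eight, and we count only the essential ones. They form a compact set over any compact family, because the homotopy classes of the lobes are locally constant and short loops are null-homotopic. The count over a boundary is thus the count of the ends of a compact $1$-manifold, and vanishes. So the counts are defined on homology, naturally in the coefficients.

## 3. Knots and the coproduct

In this section we identify the first nonzero homology group of $(\mathcal LM,\mathcal KM)$ and compare the resulting obstruction with the coproduct.

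### 3.1. The operations $\Delta$ and $\delta$

The lowest-degree part of the coproduct is the map
$$\Delta:H_{d-1}(\mathcal LM;A)\to S(M)\otimes A.$$
It counts essential solutions of $\gamma(t)=\gamma(0)$ with $0<t<1$, labelled by $(\gamma|_{[0,t]},\gamma|_{[t,1]})$.

Similarly,
$$\delta:H_{d-2}(\mathcal LM,\mathcal KM;A)\to R(M)\otimes A$$
counts essential solutions of $\gamma(t)=\gamma(s)$ over unordered pairs of distinct points of $S^1$. Choose representatives $s<t<s+1$. The label is $(\gamma|_{[s,t]},\gamma|_{[t,s+1]})$, and the local orientation is induced, in a chart, by
$$(z,s,t)\longmapsto\gamma_z(t)-\gamma_z(s),\tag{3.1}$$
where $z$ is the parameter of the cycle. Interchanging the two points swaps two variables and negates (3.1). This gives the sign $(-1)^{d-1}$, so $\delta$ is well defined. We also write $\delta$ for its precomposition with the map from $H_{d-2}(\mathcal LM;A)$.

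Let $B:H_*(\mathcal LM;A)\to H_{*+1}(\mathcal LM;A)$ be given by rotating the parametrisation.

**Lemma 3.1.**

1. *$\Delta\circ B=2\delta$ in $R(M)\otimes A$.*
2. *$\Delta$ can also be computed from the equation $\gamma(t)=\gamma(-t)$, $0<t<\frac12$, with first lobe $\gamma|_{[-t,t]}$.*

*Proof.* The left side of (1) counts the same solutions as $\delta$, but over ordered pairs. For (2), deform the pair of parameters through $(-ct,(2-c)t)$, for $0\le c\le1$. ∎

### 3.2. The discriminant

**Proposition 3.2.** *For $d\geq4$, the pair $(\mathcal LM,\mathcal KM)$ is $(d-3)$-connected, and $\delta$ is an isomorphism from $H_{d-2}(\mathcal LM,\mathcal KM;A)$ to $R(M)\otimes A$. Consequently (1.1) is exact.*

*Proof.* Let $\Sigma$ consist of the immersions that identify exactly one pair of points of $S^1$ and have independent tangent vectors there. By multijet transversality, a generic family of dimension less than $d-2$ consists of knots. A generic family of dimension $d-2$ leaves $\mathcal KM$ at finitely many points, where it crosses $\Sigma$ transversally.

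This proves the connectivity statement, so it suffices to treat $A=\mathbb Z$. By the relative Hurewicz theorem, $H_{d-2}(\mathcal LM,\mathcal KM)$ is generated by small normal discs to $\Sigma$.

Mark a point of $\Sigma$ by ordering its two branches and choosing a local orientation at its double point. Through (3.1) this orients the normal disc, giving a class $\mu$ that is locally constant in the marked point.

Suppose two marked points have homotopic figure eights, compatibly with the local orientations. Join them by a path of loops retaining the double point. Every further degeneration has codimension at least $d-2\ge2$, so the path can be chosen in $\Sigma$. Hence $\mu$ depends only on the symbol $[a,b]$, and it satisfies the conjugation and interchange relations.

If a lobe is null-homotopic, we may therefore take it to be a small curl, obtained by unfolding a cusp:
$$t\longmapsto(t^2,\ t^3-ct,\ tw),\qquad (c,w)\in\mathbb R\times\mathbb R^{d-2}.$$
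This curve fails to be embedded only for $w=0$ and $c\ge0$. In the cylinder $|c|,|w|\le\varepsilon$, the normal disc is the face $c=\varepsilon$. It is homotopic rel boundary to the union of the other faces, which lies in $\mathcal KM$. So $\mu=0$ in this case.

We obtain a surjection $\mu:R(M)\to H_{d-2}(\mathcal LM,\mathcal KM)$, and $\delta\mu$ is the identity by construction. ∎

## 4. The defect of a homotopy equivalence

In this section we prove Theorem 1. The argument is that of [KP, §§5, 9], carried out in the lowest degree. We include it because we need the two lobes to retain their common base point.

Fix $f:M\to N$, and orient the universal covers so that $f$ has degree one. Then $f$ identifies $\mathcal O$, $S$, $R$ and loop space homology for the two manifolds.

### 4.1. The trace

Let $P\subset\mathbb R^r$ be a normal disc bundle of $N$, with $r$ large. Perturb $f$ to an embedding $M\to\operatorname{int}P$, with normal disc bundle $P'\subset\operatorname{int}P$. Then $W=P\setminus\operatorname{int}P'$ is an $h$-cobordism [KP, §10], whose torsion is $\tau(f)$.

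Choose a strong deformation retraction $F_s$ of $P$ onto $P'$, with $F_s(P)\subset\operatorname{int}P$ for $s>0$. A solution of $F_s(p)=p$ determines a loop $\lambda=F_{[0,s]}(p)$. The solutions for which $\lambda$ is not null-homotopic form a compact subset
$$T\subset\operatorname{int}W\times(0,1).$$
After perturbing $F$, this is a closed oriented $1$-manifold. Its loops define $[T]\in H_1(\mathcal LN;\mathbb Z)$. This is the part of the trace of [KP, §8] carried by essential loops.

For $z\in H_{d-1}(\mathcal LN;A)$, intersect $\operatorname{ev}_0(z)$ with $\operatorname{ev}_0[T]$ in $N$. Each intersection point gives a loop $\gamma$ of $z$, a loop $\lambda$ of $T$, and a local orientation at their common base point. Summing over these points, define
$$\Xi(z)=\sum\big([\gamma\lambda,\lambda^{-1}]-[\lambda,\lambda^{-1}\gamma]\big)\in S(N)\otimes A.$$

### 4.2. Stability

Let $\partial\mathcal LP$ consist of the loops based in $\partial P$. Let $\phi$ be the time-one map of a small vector field on $P$ that points inwards along $\partial P$. Define
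$$\Delta_P:H_{r-1}(\mathcal LP,\partial\mathcal LP;\mathcal O\otimes A)\to S(N)\otimes A$$
by counting essential solutions of $\gamma(0)=\phi(\gamma(t))$. The lobes are closed up along the short flow line. There are no solutions on $\partial\mathcal LP$, and linear interpolation of vector fields shows that the count does not depend on $\phi$.

For $z\in H_{d-1}(\mathcal LN;A)$, let $\hat z$ be its image under the Thom isomorphism. To represent $\hat z$, take each loop $\gamma$ of $z$ and each point $p$ of the fibre disc over $\gamma(0)$. Form the loop that runs radially from $p$ to $\gamma(0)$, around $\gamma$, and back.

**Lemma 4.1.** *$\Delta_P(\hat z)=\pm\Delta_N(z)$, with a sign depending only on $r$ and $d$.*

*Proof.* Take $\phi$ radial. A solution on either radial segment has a null-homotopic lobe. On the middle segment the equation reads $p=\gamma(t)$. This says that $p$ is the centre of its fibre and that $\gamma(t)=\gamma(0)$. ∎

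Restrict $\hat z$ to the loops based in $P'$ and apply $F_1$. The resulting class $z'$ of $(\mathcal LP',\partial\mathcal LP')$ is the Thom image of $f_*^{-1}z$. Indeed, the inverse Thom isomorphisms are given by capping with the pullbacks under $\operatorname{ev}_0$ of the Thom classes. The Thom class of $P'$, extended by zero, equals that of $P$, since these classes are Poincaré dual to $f_*[M]$ and $[N]$.

### 4.3. Proof of Theorem 1

Choose the vector field defining $\phi$ to be supported near $\partial P\cup\partial P'$, and to point into $P'$ along $\partial P'$. If it is small enough, the essential fixed points of $\phi F_s$ lie near $T$, where $\phi F_s=F_s$. They are therefore exactly the points of $T$.

Over a cycle representing $\hat z$, consider the equation
$$\gamma(0)=\phi F_s(\gamma(t)),\qquad(s,t)\in[0,1]^2.$$
Close up the two arcs of $\gamma$ using the track of $\gamma(t)$ under $F$ and $\phi$. The essential solutions form a compact $1$-chain, disjoint from $\partial\mathcal LP$. Its boundary has four parts.

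- On $s=0$ it is $\Delta_P(\hat z)$.
- On $s=1$ the equation forces $\gamma(0)\in\operatorname{int}P'$, and the count is $\Delta_{P'}(z')$.
- On $t=0$ it consists of the solutions with $(\gamma(0),s)\in T$, labelled $[\lambda,\lambda^{-1}\gamma]$.
- On $t=1$ it consists of the same solutions, labelled $[\gamma\lambda,\lambda^{-1}]$.

Opposite sides of the square have opposite orientations. Lemma 4.1, applied to $P$ and to $P'$, now gives
$$\Delta_N-\Delta_M=\pm\Xi.$$
Precompose with $B$ and apply Lemma 3.1(1). ∎

*Proof of Corollary 1.1.* If $f$ is simple, $W$ is a product by the $s$-cobordism theorem. Retracting along the product lines gives $T=\emptyset$. So $\delta_M=\delta_N$ over $\mathbb F$, and the claim follows from (1.1). ∎

## 5. Lens spaces

In this section we compute $\Delta$ for $Q=L(m;q_1,\dots,q_n)$, where $n\ge2$.

We identify $\pi_1Q$ with $\mathbb Z/m$ using $g$. Let $\langle a\rangle\in\{0,\dots,m-1\}$ be the residue of $a$, and let $\bar q_i$ be the inverse of $q_i$ modulo $m$. For $a\ne0,\alpha$ put
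$$c_\alpha(a)=\sum_{i\,:\,\langle aq_i\rangle<\langle\alpha q_i\rangle}\bar q_i. \tag{5.1}$$

We also need the covers $Q_j=S^{2n-1}/\langle g^j\rangle$, where $j$ divides $m$. Suppose $\alpha$ is a multiple of $j$. For $y\in H_{2n-2}(\mathcal L_\alpha Q_j;A)$, project $y$ to $\mathcal LQ$ and apply $\Delta$. Write $\Delta_a(y)\in A$ for the coefficient of $[a,\alpha-a]$.

For $\alpha\ne0$, choose smooth functions $\psi_i:\mathbb R\to\mathbb R$ with
$$\psi_i'>0,\qquad \psi_i(0)=0,\qquad \psi_i(t+1)=\psi_i(t)+\langle\alpha q_i\rangle,$$
such that no two take integer values at the same $t\in(0,1)$. For $\alpha=0$ take $\psi_i=0$. Then
$$G_t=\operatorname{diag}\big(e^{2\pi i\psi_1(t)/m},\dots,e^{2\pi i\psi_n(t)/m}\big)$$
is a homotopy from the identity of $Q_j$ to itself. Its tracks define a section $\rho:Q_j\to\mathcal L_\alpha Q_j$ of $\operatorname{ev}_0$.

The fibre of $\operatorname{ev}_0$ is equivalent to $\Omega S^{2n-1}$. The fundamental group acts trivially on its first nonzero reduced homology group, since $g$ preserves orientation. Hence $\operatorname{ev}_0$ is a homology isomorphism below degree $2n-2$, and
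$$H_{2n-2}(\mathcal L_\alpha Q_j;A)=A\cdot v\ \oplus\ \rho_*H_{2n-2}(Q_j;A). \tag{5.2}$$
Here $v$ is a family of based loops whose lifts sweep out $S^{2n-1}$ with degree $\pm1$.

Let $x$ be the image under $\rho_*$ of a class in $H_{2n-2}(Q_j;\mathbb Z/(m/j))$ whose intersection number with the loop $g^j$ is $\pm1$. For $A=\mathbb F_p$, the last summand of (5.2) is generated by $x$ if $p$ divides $m/j$, and is zero otherwise.

**Proposition 5.1.** *The signs of $v$ and $x$ can be chosen so that, for all $a\ne0,\alpha$,*
$$\Delta_a(v)=1,\qquad \Delta_a(x)=c_\alpha(a)\pmod{m/j}.$$

*Proof.* If the lifted paths of $v$ start at $z_0$, then $\Delta_a(v)$ counts their passages through $g^az_0$. This is the degree of the sweep.

For $x$ we must find the fixed points of the homotopy $G$ on $Q$ whose loops lie in class $a$. That is, we solve
$$G_t(z)=g^az,\qquad 0<t<1.$$
If $z_i\neq0$, this forces $\psi_i(t)=\langle aq_i\rangle$. By the choice of the $\psi_i$, only one coordinate of $z$ can be nonzero. So the solution set has one copy of the $i$th coordinate circle for each $i$ with $\langle aq_i\rangle<\langle\alpha q_i\rangle$.

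On each complex normal direction to this circle, the derivative of $g^{-a}G_t(z)-z$ is multiplication by a nonzero complex number. The derivative in $t$ is a positive multiple of the tangent vector to the circle. Thus all these circles are transverse solutions, and they occur with the same sign relative to their standard orientations.

The $i$th coordinate circle of $Q_j$ represents $\bar q_i$ times the class of $g^j$. Intersecting with the cycle defining $x$ gives (5.1). ∎

**Remark 5.2.** Formally, $\sum_a c_\alpha(a)g^a$ is $(g^\alpha-1)$ times the logarithmic derivative of the Reidemeister torsion $\prod_i(g^{\bar q_i}-1)$, with the term in $g^\alpha$ omitted.

## 6. Products with spheres

In this section we show that multiplying by an even-dimensional sphere turns the coproduct of $Q$ into the obstruction $\delta$. Let $Q=L(p;q_1,\dots,q_n)$ with $p$ an odd prime, let $k\ge2$ be even, and put $M=Q\times S^k$.

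The dimension $d$ is odd, so $R_\alpha$ is free on the unordered pairs $[a,\alpha-a]$ with $a\ne0,\alpha$. A function $c$ with $c(a)=c(\alpha-a)$ is therefore determined mod $p$ by the sum $\sum_a c(a)[a,\alpha-a]$. The function $c_\alpha$ has this symmetry.

### 6.1. A family of loops on the sphere

Regard $S^k$ as the unit sphere of $\mathbb R\times\mathbb R^k$. The great circles
$$t\longmapsto(\cos2\pi t,\ w\sin2\pi t),\qquad |w|=1,\quad w_k\ge0,$$
form a $(k-1)$-disc of loops. Those on its boundary lie in the equator.

Identify the lower hemisphere with the unit ball of $\mathbb R\times\mathbb R^{k-1}$ by stereographic projection. The same formula, now with $w\in\mathbb R^{k-1}$ and $|w|\le1$, gives a second disc of loops with the same boundary. Let $u$ be the union of the two discs.

All these loops are based at $(1,0)$, and they pass through each point of the open upper hemisphere exactly once, regularly. Hence $u$ generates
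$$H_{k-1}(\Omega S^k)=H_{k-1}(\mathcal LS^k)=\mathbb Z.$$
Every loop of $u$ is embedded except the folded segment $w=0$, whose double points are the pairs $(-t,t)$ with $0<t<\frac12$. Along them, the double point equation has invertible derivative in the variables $w$ and $s+t$. The sign of this derivative is independent of $t$, by continuity.

**Proposition 6.1.** *The image of $\delta:H_{d-2}(\mathcal L_\alpha M;\mathbb F_p)\to R_\alpha\otimes\mathbb F_p$ is spanned by*
$$\pm\delta(v\times u)=E_\alpha:=\sum_{a\neq0,\alpha}[a,\alpha-a],\qquad \pm\delta(x\times u)=\sum_{a\ne0,\alpha}c_\alpha(a)[a,\alpha-a].$$
*Its dimension is $1$ if $c_\alpha$ is constant mod $p$, and $2$ otherwise.*

*Proof.* A double point of a loop in $y\times u$ must lie over the folded segment. It is then a solution of $\gamma(t)=\gamma(-t)$ for a loop $\gamma$ of $y$. The derivative is block triangular, so Lemma 3.1(2) gives
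$$\delta(y\times u)=\pm\sum_a\Delta_a(y)[a,\alpha-a].$$
The two formulas now follow from Proposition 5.1.

By the Künneth theorem and (5.2), it remains to show that $\delta(y\times z)=0$ for $z\in H_i(\mathcal LS^k;\mathbb F_p)$ with $i\ne k-1$. There are no nonzero classes with $0<i<k-1$.

If $i=0$, represent $z$ by a knot. If $i>k$, then $\deg y<\dim Q-2$, and $y$ is represented by knots by general position. In both cases the product family consists of knots.

If $i=k$, then $y$ is the reduction of a class in $H_{2n-3}(\mathcal L_\alpha Q;\mathbb Z)=\mathbb Z/p$. The class $z$ also lifts to $\mathbb Z$, since $H_{k-1}(\mathcal LS^k;\mathbb Z)$ is torsion-free. So $y\times z$ lifts to an integral torsion class, which $\delta$ kills because $R_\alpha$ is free. ∎

By (1.1),
$$b_{d-3}(\mathcal K_\alpha M;\mathbb F_p)=b_{d-3}(\mathcal L_\alpha M;\mathbb F_p)+\operatorname{rank}R_\alpha-\dim\operatorname{im}\delta. \tag{6.1}$$
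All terms are finite, and the first two on the right are homotopy invariants.

### 6.2. Proof of Theorem 3

The truth value of $\langle a\rangle<\langle\alpha\rangle$ is constant on $a\ne0,\alpha$ exactly when $\alpha\in\{0,\pm1\}$.

For $L(7;1,1)$, it follows that $c_\alpha$ is constant for exactly three values of $\alpha$. The total rank of $\delta$ is $3+2\cdot4=11$.

For $L(7;1,2)$, the weights $\bar q_i$ are $1$ and $4$, and the sums $0,1,4,5$ are distinct mod $7$. So $c_\alpha$ is constant exactly when both $\alpha$ and $2\alpha$ lie in $\{0,\pm1\}$, that is, when $\alpha=0$. The total rank is $1+2\cdot6=13$.

The result follows from (6.1). ∎

### 6.3. Units

We use two known facts. First, if $\pi_2N=0$, the class of $[T]$ in $H_1(\mathcal LN,N)$ is the Dennis trace of $\tau(f)$ [GN, Theorem 7.2], [KP, Proposition 8.3]. This holds up to conventions for signs and for the direction of loops, which do not affect what follows. Second, every element of $\operatorname{Wh}(\mathbb Z/p)$ is represented by a unit $\eta\in\mathbb Z[g]/(g^p-1)$ of augmentation $1$ that is fixed by $g\mapsto g^{-1}$ [Co, §11], [M2, §6].

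Let $D=g\,\frac{d}{dg}$, a derivation of $\mathbb F_p[g]/(g^p-1)$, and write
$$\eta^{-1}D\eta=\sum_aT(a)g^a.$$
Then $T(a)\in\mathbb Z/p=H_1(\mathcal L_aN)$ is the component of the Dennis trace in class $a$. The symmetry of $\eta$ gives $T(-a)=-T(a)$.

**Lemma 6.2.** *If $T(a)+T(1-a)$ is constant on $a\ne0,1$, then $T=0$.*

*Proof.* The hypothesis says that $T(a)-T(a-1)=\kappa$ for $2\le a\le p-1$, for some $\kappa$. Since $T(-1)=-T(1)$, this gives $T(a)=\kappa a$ for all $a$.

Let $\nu=\sum_a g^a$. Modulo $p$ we have $\nu^2=0$ and $\nu D\nu=0$. So $1+\kappa\nu$ is a unit with the same logarithmic derivative as $\eta$. The kernel of $D$ consists of constants, and both units have augmentation $1$ mod $p$, so they agree mod $p$.

Lifting $\kappa$ to an integer, we can therefore write
$$\eta=1+\kappa\nu+p\xi,$$
where $\xi$ has augmentation $-\kappa$. Evaluate at a primitive $p$th root of unity $\zeta$. The norm of $\eta(\zeta)=1+p\xi(\zeta)$ is $\pm1$, and it is congruent to $1+p\operatorname{Tr}\xi(\zeta)$ mod $p^2$. Thus $\operatorname{Tr}\xi(\zeta)\equiv0$ mod $p$.

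Every power of $\zeta$ has trace $-1$ mod $p$, so $\operatorname{Tr}\xi(\zeta)\equiv\kappa$. Hence $\kappa\equiv0$. ∎

### 6.4. Proof of Theorem 2

Here $n=p$ and all $q_i=1$, so $c_\alpha=0$ mod $p$. By Proposition 6.1, $\delta_M(x\times u)=0$, and $\delta_M$ has image $\mathbb F_pE_\alpha$ on each component.

For $z\in H_{d-2}(\mathcal L_\alpha M;\mathbb F_p)$, let $\sigma(z)$ be the intersection number of $\operatorname{ev}_0(Bz)$ with the loop $g$. By Theorem 1,
$$2(\delta_N-\delta_M)(z)=\pm\sigma(z)\sum_{a\ne0}T(a)\big([\alpha+a,-a]-[a,\alpha-a]\big).$$
Since $T$ is odd and the symbols are symmetric, the right side is $\pm\sigma(z)X_\alpha$, where
$$X_\alpha=\sum_{a\ne0,\alpha}\big(T(a)+T(\alpha-a)\big)[a,\alpha-a].$$

To compute $\sigma(y\times u)$, place $g$ over a point of the open upper hemisphere. The family $u$ passes through that point once, at some time $t$. So $\sigma(y\times u)$ is, up to sign, the intersection number of $\operatorname{ev}_t(y)$ with $g$ in $Q$. This gives
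$$\sigma(v\times u)=0,\qquad\sigma(x\times u)=\pm1.$$

It follows that the image of $\delta_N$ on the component $\alpha$ is spanned by $E_\alpha$ and $X_\alpha$. Formula (6.1), which also holds for $N$, gives the inequality.

Equality holds exactly when every $X_\alpha$ is a multiple of $E_\alpha$. This is so if $T=0$. Conversely, for $\alpha=1$ it implies $T=0$ by Lemma 6.2. ∎

**Remark 6.3.** Strict inequality occurs. For $p=5$, let $N$ be the far end of an $h$-cobordism on $M$ with torsion $\eta=g+g^{-1}-1$. The induced equivalence has torsion $\eta^{\pm2}$, and $D\eta\ne0$.

## 7. Proof of Theorems 4 and 5

In this section $m=8n$, and $M$ and $N$ are the manifolds of Theorem 4.

### 7.1. The homotopy equivalence

Two lens spaces of order $m$ and dimension $2n-1$ are homotopy equivalent if the products of their weights differ by the $n$th power of a unit mod $m$ [Co, §29].

Write $n=2^en'$ with $n'$ odd. Choose $\kappa\equiv1$ mod $n'$ and $\kappa\equiv5$ mod $2^{e+3}$. Since $5^n\equiv1+2^{e+2}$ mod $2^{e+3}$, we get $\kappa^n\equiv4n+1$ mod $8n$. So the two lens spaces in Theorem 4 are homotopy equivalent.

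The manifold $M(Q)$ is the sphere bundle of $\ell\oplus\mathbb R$, where $\ell$ is the unique nontrivial real line bundle on $Q$. A homotopy equivalence preserves $\ell$, and hence $M\simeq N$.

The group $\pi_1M(Q)=\mathbb Z\rtimes\mathbb Z/m$ acts on $S^{2n-1}\times\mathbb R$, with generators
$$g(z,\theta)=(gz,-\theta),\qquad h(z,\theta)=(z,\theta+1).$$
The orientation double cover is $Q_2\times S^1$.

### 7.2. Torsion in every component

**Proposition 7.1.** *For every $\alpha$, the group $H_{2n-3}(\mathcal K_\alpha M;\mathbb Z)$ has an element of order $n$.*

*Proof.* Let $Q=L(8n;1,\dots,1)$, so that $g$ is a scalar. Let $V$ be the space of orthonormal $2$-frames in $\mathbb C^n$, modulo the scalar $g^2$. A point of $V$ determines an embedding
$$M(L(8n;1,1))\hookrightarrow M,$$
and these embeddings are isomorphisms on $\pi_1$.

Represent $\alpha$ by a knot in this $4$-manifold, based at the image of $((1,0),0)$. Its images under the embeddings give a map $V\to\mathcal K_\alpha M$. Following this map by $\operatorname{ev}_0$ and the projection to $Q$ gives the composite $V\to Q_2\to Q$ that remembers the first vector of the frame.

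The map $V\to Q_2$ is the unit sphere bundle of the pullback of $T\mathbb{CP}^{n-1}$. Its Euler class is divisible by $\chi(\mathbb{CP}^{n-1})=n$. By the Gysin sequence,
$$H_{2n-2}(V;\mathbb Z/n)\to H_{2n-2}(Q_2;\mathbb Z/n)$$
is onto. Applying the integral Bockstein to a lift of a generator gives a class in $H_{2n-3}(V;\mathbb Z)$ killed by $n$. Its image in $H_{2n-3}(Q_2)=\mathbb Z/4n$ has order $n$.

The map from this group to $H_{2n-3}(Q)=\mathbb Z/8n$ is multiplication by $2$, which is injective. So the image of our class in $H_{2n-3}(\mathcal K_\alpha M)$ has order exactly $n$. ∎

### 7.3. A component without torsion

Now let $Q=L(8n;1,\dots,1,4n+1)$ and $\alpha=hg^2\in\pi_1N$.

The centraliser of $\alpha$ is the orientation-preserving subgroup. So the double cover induces an equivalence
$$\mathcal L_\alpha N\simeq\mathcal L_2Q_2\times S^1. \tag{7.1}$$
The first factor is included by the map $\iota(\gamma)(t)=[\gamma(t),t]$.

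**Lemma 7.2.** *The group $R_\alpha$ is free. The symbols $e_a=[g^a,g^{-a}\alpha]$, for odd $a\in\mathbb Z/m$, are distinct members of a basis. For $y\in H_{2n-2}(\mathcal L_2Q_2;A)$,*
$$\delta(\iota_*y)=\pm\sum_{a\text{ odd}}\Delta_a(y)\,e_a.$$

*Proof.* Consider the homomorphism $\pi_1N\to\mathbb Z/2\times\mathbb Z/m$ sending $h$ to $(1,0)$ and $g$ to $(0,1)$. It sends $\alpha$ to $(1,2)$. The two entries of any symbol in $R_\alpha$ thus have different first coordinates, so no conjugation interchanges them.

An element centralising both entries centralises their product, and so preserves orientation. Hence no symbol is identified with its own negative, and $R_\alpha$ is free on the classes of symbols. The entries of $e_a$ map to $(0,a)$ and $(1,2-a)$, which distinguishes the $e_a$.

A double point of $\iota(\gamma)$ must occur at a pair $(-t,t)$ with $0<t<\frac12$. There it is a solution of
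$$\tilde\gamma(t)=g^a\tilde\gamma(-t),\qquad a\text{ odd},$$
where $\tilde\gamma$ is a lift to the sphere. Its first lobe represents $g^a$, so its label is $\pm e_a$.

In the circle direction the double point equation is $s+t=0$, which is transverse with constant sign. The remaining equation is the one computing $\Delta_a$ in Lemma 3.1(2). ∎

**Proposition 7.3.** *The group $H_{2n-3}(\mathcal K_\alpha N;\mathbb Z)$ is torsion-free.*

*Proof.* We have $\langle2q_i\rangle=2$ for all $i$, and $4n+1$ is its own inverse mod $8n$. Proposition 5.1 and Lemma 7.2 give
$$\pm\delta(\iota_*v)=\sum_{a\text{ odd}}e_a,\qquad \pm\delta(\iota_*x)=(n-1)e_1+e_{4n+1}\pmod{4n}. \tag{7.2}$$
By (5.2) and (7.1), the group $H_{2n-2}(\mathcal L_\alpha N;\mathbb Z)$ is generated by $\iota_*v$ and torsion classes. The latter are killed by $\delta$. Thus the integral cokernel of $\delta$ is
$$C=R_\alpha\Big/\mathbb Z\cdot\sum_{a\text{ odd}}e_a,$$
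which is torsion-free.

Suppose $z\in H_{2n-3}(\mathcal K_\alpha N;\mathbb Z)$ is killed by a prime $p$. Then $z$ is the integral Bockstein of a class in $H_{2n-2}(\mathcal K_\alpha N;\mathbb F_p)$. The image of that class in the homology of $\mathcal L_\alpha N$ has the form
$$w=c\,\iota_*v+c'\,\iota_*x+w_0.$$
Here $w_0$ is the reduction of an integral torsion class, and the term in $x$ is absent unless $p$ divides $4n$.

Since $w$ comes from knots, $\delta(w)=0$. By (7.2), the coefficient of $e_3$ gives $c=0$. The coefficient of $e_{4n+1}$ then gives $c'=0$.

So $w=w_0$ has zero Bockstein, and $z$ maps to zero in $H_{2n-3}(\mathcal L_\alpha N;\mathbb Z)$. By (1.1), $z$ lies in $C$. Hence $z=0$. ∎

Theorem 4 follows from §7.1 and Propositions 7.1 and 7.3.

*Proof of Theorem 5.* For $d=2n$, use Theorem 4. When $d=4$, the group $H_{d-3}$ is the abelianisation of $\pi_1$, which gives the last assertion.

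For odd $d$, use the manifolds of Theorem 3 with $k=d-3$. They are homotopy equivalent because $2\equiv3^2$ mod $7$. Their knot spaces have isomorphic integral homology in degree $d-4$, by Proposition 3.2. They have different Betti numbers mod $7$ in degree $d-3$. By the universal coefficient theorem, their integral homology groups in degree $d-3$ are not isomorphic. ∎
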